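\documentclass[11pt]{amsart}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Mat}{\mathrm{M}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}

\title[Free entropy dimension and $K_2$]{Free Entropy Dimension\\ and $K_2$ of II$_1$ Factors}
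\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
De la Harpe and McDuff proved that the unitary group of a properly infinite von Neumann algebra is acyclic as a discrete group, and left open the case of II$_1$ factors. We show that free entropy dimension is an obstruction. If a II$_1$ factor, or just its ultrapower, contains a tuple whose free entropy dimension in the presence of the ambient algebra exceeds one, then its algebraic $K_2$ has infinite rank. So does the homology of its unitary group in each positive even degree.

In particular this holds for every II$_1$ factor elementarily equivalent to a free group factor or to an ultraproduct of matrix algebras.
\end{abstract}
\maketitle

\section{Introduction}

The first two algebraic $K$-groups of a II$_1$ factor $M$ do not depend on $M$. The trace identifies $K_0(M)$ with $\bR$, and the Fuglede--Kadison determinant identifies $K_1(M)$ with $\bR_{>0}$ \cite{FH,LR}. Likewise the unitary group $U(M)$, which we always regard as discrete, is perfect \cite{Broise,FH}. De la Harpe and McDuff \cite{HM} showed that unitary groups of properly infinite algebras have no reduced homology at all. This raises the question of whether $H_2(U(M);\bZ)$ and the higher homology groups vanish for a II$_1$ factor. Sarkowicz \cite{Sarkowicz} showed that the universal cover of $U(M)$ in the norm topology, the evident candidate for a perfect central extension, is not perfect, and records the question as open.

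Our main theorem is a general criterion for these groups to be large. For a finite tuple $x$ in $M$, write $\delta_0(x:M)$ for Voiculescu's free entropy dimension of $x$ in the presence of $M$ (Definition \ref{defn:delta}). When $x$ generates $M$ this is the usual $\delta_0(x)$ of \cite{Voiculescu}. Fix a free ultrafilter $\omega$ on $\bN$ and write $M^\omega$ for the tracial ultrapower. As $U(M)$ is perfect it lies in the commutator subgroup $E(M)$ of $GL(M)$, so there is a homomorphism
$$H_2(U(M);\bZ) \longrightarrow H_2(E(M);\bZ) = K_2(M).$$

\begin{MainThm}\label{Main}
Let $M$ be a II$_1$ factor, not necessarily separable. Suppose that either
\begin{enumerate}[(i)]
\item $\delta_0(x:M)>1$ for some finite tuple $x$ in $M$, or
\item $\delta_0(x:M^\omega)>1$ for some finite tuple $x$ in $M^\omega$.
\end{enumerate}
Then the image of $H_2(U(M);\bZ)$ in $K_2(M)$ has infinite rank. The same is true of the image of $H_2(U(pMp);\bZ)$ for every non-zero projection $p \in M$.
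\end{MainThm}

Thus a purely ring-theoretic property of $M$, that $K_2(M)$ has finite rank, forces $\delta_0(x) \leq 1$ for \emph{every} generating tuple $x$. The hypothesis holds for the free group factors $L(\bF_n)$ with $2 \le n < \infty$ \cite{Voiculescu}, and for many free products amalgamated over hyperfinite subalgebras \cite{BDJ}. However, no freeness is assumed or used in the proof.

\vspace{2ex}

We give two applications. Hypothesis (ii) depends only on the first-order theory of $M$. In \S\ref{sec:Elementary} we deduce that $K_2(M)$ has infinite rank whenever $M$ is elementarily equivalent to a factor with generators of free entropy dimension greater than one, or to an ultraproduct of matrix algebras. In \S\ref{sec:Homology} we show that under either hypothesis $H_{2j}(U(M);\bQ)$ is infinite-dimensional for all $j \geq 1$. The question above therefore has a negative answer for all these factors.

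\vspace{2ex}

The proof rests on a fact about cobordism. The representations of a surface group carry Goldman's symplectic form \cite{Goldman}, and this form vanishes on any family of representations which extends over a null-cobordism. We write the form on the bar complex, as Karshon does \cite{Karshon}, and apply this principle to microstates.

There are two difficulties. Microstates satisfy relations only approximately, and their extensions need not vary continuously. We deal with this by a quantitative Sard theorem, proved by the integral-geometric method of Yomdin \cite{YC}. Secondly, the microstates may fill only a small fraction of the available dimensions, and so may be isotropic for any surface chosen in advance. We deal with this by cutting the generators into many matrix entries and pairing these off at random.

Bounding microstate spaces by linearising relations is an idea of Jung \cite{JungRank}, developed by Shlyakhtenko \cite{Shlyakhtenko} and by Hayes, Jekel and Kunnawalkam Elayavalli \cite{HJK}. Here we must bound a \emph{projection} of such a space, with no control on the number of variables projected away. A related problem, on derivations defined on the whole of a free group factor, is studied in \cite{HKSY}.

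\subsection{Outline}
In \S\ref{sec:Recollections} we recall free entropy dimension and see how it behaves on passing to corners. In \S\ref{sec:Surfaces} we construct the homology classes and compute their 2-forms. The two difficulties above are treated in \S\ref{sec:Sard} and \S\ref{sec:Matchings}, and Theorem \ref{Main} is proved in \S\ref{sec:Proof}. The applications occupy \S\ref{sec:Elementary} and \S\ref{sec:Homology}.

\section{Recollections on free entropy dimension}\label{sec:Recollections}

We give $\Mat_N = \Mat_N(\bC)$ its normalised trace $\tr$ and the real inner product $\langle a,b\rangle = \mathrm{Re}\tr(a^*b)$. Tuples of matrices have the direct sum inner product, with norm $\|\cdot\|_2$. Write $P_\epsilon(S)$ for the largest cardinality of an $\epsilon$-separated subset of $S$. The \emph{law} of a tuple in a tracial von Neumann algebra is the collection of its $*$-moments, and laws are topologised by convergence of each moment.

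\begin{defn}\label{defn:delta}
Let $x$ and $y$ be finite tuples of contractions in a tracial von Neumann algebra $M$, and let $\cO$ be a neighbourhood of the law of $(x,y)$. Let $\Gamma_N(\cO)$ be the set of tuples $X$ of contractions in $\Mat_N$ such that $(X,Y)$ has law in $\cO$ for some tuple of contractions $Y$. Put
$$p_\epsilon(x:y) := \inf_{\cO}\limsup_{N \to \infty} \frac{\log P_\epsilon(\Gamma_N(\cO))}{N^2}, \qquad \delta_0(x:y) := \limsup_{\epsilon \to 0}\frac{p_\epsilon(x:y)}{|\log \epsilon|},$$
and $\delta_0(x:M) := \inf_y \delta_0(x:y)$. A general tuple is first scaled to consist of strict contractions.
\end{defn}

For empty $y$ this is Voiculescu's $\delta_0(x)$, by Jung's packing formula \cite{JungLemma}. We shall use a standard compactness argument: matrix tuples whose laws converge to that of $x$ give a trace-preserving embedding of $W^*(x)$ into a matrix ultraproduct, and contractions there lift to contractions.

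\begin{lem}\label{lem:Generate}
If $x$ generates $M$ then $\delta_0(x:M) = \delta_0(x:M^\omega) = \delta_0(x)$.
\end{lem}
\begin{proof}
Let $y$ be in $M^\omega$ and let $\cO$ be an open neighbourhood of the law of $(x,y)$. It contains the law of $(x,y')$ for some $y'$ in $M = W^*(x)$. By compactness, every matrix tuple of contractions with law close enough to that of $x$ lies in $\Gamma_N(\cO)$. Hence $p_\epsilon(x:y)$ does not depend on $y$.
\end{proof}

\begin{lem}\label{lem:Subadditive}
If each entry of $x$ is a $*$-polynomial in the tuples $x'$ and $x''$, then $\delta_0(x:M) \leq \delta_0(x':M) + \delta_0(x'':M)$.
\end{lem}
\begin{proof}
Given $y'$ and $y''$, take $y = (x',x'',y',y'')$. Let $\cO'$ and $\cO''$ be neighbourhoods of the laws of $(x',y')$ and $(x'',y'')$. For small enough $\cO$, the set $\Gamma_N(\cO)$ lies within $\epsilon$ of the image of $\Gamma_N(\cO') \times \Gamma_N(\cO'')$ under the given polynomials. These are Lipschitz on contractions, uniformly in $N$. So $p_{C\epsilon}(x:y) \leq p_\epsilon(x':y') + p_\epsilon(x'':y'')$ for a constant $C$.
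\end{proof}

\begin{lem}\label{lem:Corner}
Let $M = \Mat_d(P)$ be a II$_1$ factor and $x$ an $n$-tuple of contractions in $M$. Let $z$ be the $2nd^2$-tuple in $P$ of real and imaginary parts of the matrix entries of $x$. Then $\delta_0(z:P) \geq d^2(\delta_0(x:M)-1)$.
\end{lem}
\begin{proof}
Write $x = L(z)$, where $L$ is the linear map assembling matrices from their entries. Given $y$ in $P$, let $y'$ consist of $1 \otimes y$ and the matrix units of $\Mat_d$. Fix $\epsilon \in (0,1)$ and a neighbourhood $\cO$ of the law of $(z,y)$.

We claim that if $\cO'$ is a small enough neighbourhood of the law of $(x,y')$ and $N$ is large enough, then each element of $\Gamma_N(\cO')$ is within $\epsilon$ of some
$$V(L(Z) \oplus 0)V^*, \qquad V \in U(N), \quad Z \in \Gamma_{\lfloor N/d \rfloor}(\cO).$$
Otherwise a sequence of counterexamples gives an embedding of $W^*(x,y')$ into $\prod_\omega \Mat_{N_j} \cong \Mat_d(\prod_\omega \Mat_{\lfloor N_j/d\rfloor})$. After conjugating by a unitary we may suppose that it preserves the matrix units. Lifting this unitary and the images of $z$ and $y$ gives a contradiction.

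The group $U(N)$ is the image under the $1$-Lipschitz map $\exp$ of a ball of radius $\pi$ in its Lie algebra, so it has an $\epsilon$-net with at most $(3\pi/\epsilon)^{N^2}$ points. Hence
$$p_{C\epsilon}(x:y') \leq \log(3\pi/\epsilon) + d^{-2}p_\epsilon(z:y)$$
for a constant $C = C(n,d)$, and the lemma follows.
\end{proof}

\section{Surface classes and their 2-forms}\label{sec:Surfaces}

\subsection{The Dennis trace}
For a unital $\bQ$-algebra $A$, let $(A^{\otimes(*+1)},b)$ be the Hochschild complex and $HH_*(A)$ its homology. Tensor products are algebraic and over $\bQ$. The formula
$$\Delta[a_1|\cdots|a_j] := (a_1\cdots a_j)^{-1} \otimes a_1 \otimes \cdots \otimes a_j$$
defines a chain map from the bar complex of the group of units of $A$ to the Hochschild complex. On homology it factors through $H_*(GL(A);\bZ)$ \cite[\S 8.4]{Loday}. In particular, if $A$ is a II$_1$ factor then $\Delta_* : H_2(U(A);\bZ) \to HH_2(A)$ factors through $K_2(A)$.

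Let $\bF_{g+l}$ be the free group on letters $u_1,\ldots,u_g,y_1,\ldots,y_l$, and put
$$\Lambda_l := \Mat_2(\bQ[\bF_{g+l}]).$$
Each $f \in \Lambda_l$ defines a smooth map $U(N)^{g+l} \to \Mat_{2N}$. Fix a point of $U(N)^{g+l}$. We write $f$ also for the value of this map there, and $D_vf$ for its derivative along a tangent vector $v$. The operator norm of $f$, and the norm of the linear map $v \mapsto D_vf$, are bounded independently of $N$ and of the point. Define
$$\phi_{v,v'}(f_0 \otimes f_1 \otimes f_2) := \tr\big(f_0\,(D_vf_1\,D_{v'}f_2 - D_{v'}f_1\,D_vf_2)\big).$$
The Leibniz rule and the trace property give
\begin{equation}\label{eq:Cocycle}
\phi_{v,v'} \circ b = 0.
\end{equation}

\subsection{The classes}
Let $a_1,b_1,\ldots,a_m,b_m$ be elements of a group, with commutators $k_i = a_ib_ia_i^{-1}b_i^{-1}$. The bar chain
\begin{equation}\label{eq:Chain}
\sum_{i=1}^m \big([a_i|b_i] - [b_i|a_i] - [k_i|b_ia_i]\big) + \sum_{i=2}^m [k_1\cdots k_{i-1}|k_i]
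\end{equation}
has boundary $-[k_1\cdots k_m]$.

Let $g$ be even, and let $\alpha,\beta$ be positive rationals with $\alpha^2+\beta^2=1$. Consider the units
$$a(u_i) := \begin{pmatrix} \alpha & -\beta u_i^{-1} \\ \beta u_i & \alpha \end{pmatrix} \in \Lambda_0.$$
When a unitary is substituted for $u_i$, the result is a unitary within $2\beta$ of the identity in operator norm.

A \emph{matching} $B$ is a list of $g/2$ ordered pairs $(i,j)$ which partition $\{1,\ldots,g\}$. Let $c_B$ be the chain (\ref{eq:Chain}) formed from the pairs $(a(u_i),a(u_j))$ with $(i,j) \in B$, and write $\partial c_B = -[w_B]$. For a tangent vector $v$ write $v_i \in \Mat_N$ for the derivative of $u_i$ along $v$, and put $|v|^2 = \sum_{i=1}^g\|v_i\|_2^2$ and
$$\omega_B(v,v') := \sum_{(i,j) \in B} \big(\langle v_i,v'_j\rangle - \langle v_j,v'_i\rangle\big).$$

\begin{lem}\label{lem:Form}
If $\beta$ is small enough, depending only on $g$, then at every point of every $U(N)^{g+l}$ and for every matching $B$,
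$$\Big|\frac{1}{2\beta^2}\,\phi_{v,v'}(\Delta c_B) + \omega_B(v,v')\Big| \leq \frac{1}{g}\,|v|\,|v'|.$$
\end{lem}
\begin{proof}
Take $|v|,|v'| \le 1$. All implied constants depend only on $g$. We have
$$D_va(u_i) = \beta J(v_i), \qquad J(t) := \begin{pmatrix} 0 & -t^* \\ t & 0\end{pmatrix}, \qquad \tr(J(t)J(t')) = -\langle t,t'\rangle.$$
So the chain $[a(u_i)|a(u_j)] - [a(u_j)|a(u_i)]$ contributes
$$-2\beta^2\big(\langle v_i,v'_j\rangle - \langle v_j,v'_i\rangle\big) + O(\beta^3).$$
Now expand the derivative of a commutator of two of the $a(u_i)$ by the Leibniz rule. The four terms cancel if the undifferentiated factors are replaced by $1$, so this derivative is $O(\beta^2)$ in $\|\cdot\|_2$. Hence the other terms of (\ref{eq:Chain}) contribute $O(\beta^3)$.
\end{proof}

For each $g$ we fix such $\alpha$ and $\beta$ once and for all.

Let $P$ be a II$_1$ factor and $u \in U(P)^g$. Every unitary in a II$_1$ factor is a product of 32 symmetries of trace zero, by Broise's theorem in the form given by Dowerk and Thom \cite[Corollary 3.2]{DT}. Each such symmetry is a commutator of unitaries, as it is conjugate to $\mathrm{diag}(-1,-1,1,1)$ in a unital copy of $\Mat_4$. So we may write $w_B(u)$ as a product of 32 commutators in $U(\Mat_2(P))$. Let $c'_B$ be the corresponding chain (\ref{eq:Chain}), and put
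$$\kappa_B(u) := [c_B(u) - c'_B] \in H_2(U(\Mat_2(P));\bZ).$$
This depends on the chosen commutators, and any choice will do. What matters is that their number does not grow with $g$.

\section{A Sard theorem for approximate solutions}\label{sec:Sard}

The next proposition turns a large set of approximate solutions into a large space of approximate tangent vectors. It is essential that $\epsilon_0$ depends neither on $N$ nor on the coefficients of $F$.

\begin{prop}\label{prop:Sard}
Given integers $g,e \geq 1$ and $l,r \geq 0$, there is an $\epsilon_0 \in (0,1)$ with the following property. Let $F : U(N)^g \times U(N)^l \to \Mat_N^r$ be the restriction of a real polynomial map of degree at most $e$, and put
$$S := \{u \in U(N)^g \mid \|F(u,y)\|_2 \leq 1 \text{ for some } y\}.$$
Suppose that $P_\epsilon(S) \geq \epsilon^{-(m+1)N^2}$ for some $m>0$ and $\epsilon \leq \epsilon_0$. Then there are a point $(u,y)$ with $\|F(u,y)\|_2 \leq 2$, and a subspace $T$ of the tangent space there, such that $\dim T \geq mN^2$ and
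$$\|v\|_2 \leq \epsilon^{-1}|v|, \qquad \|D_vF\|_2 \leq \epsilon^{-1}|v| \qquad \text{for all } v \in T.$$
\end{prop}
\begin{proof}
Put $G = U(N)^{g+l}$ and $n_0 = 2gN^2$, and let $V_0$ be the volume of the unit ball of $\Mat_N^g \cong \bR^{n_0}$. Constants $C_1, C_2, C_3>1$ will depend only on $g,e,l,r$. For $w \in \Mat_N^g$ and $\xi \in \Mat_N^{g+l}$ consider the function on $G$
$$h_{w,\xi}(u,y) := \epsilon^{-2}\|u-w\|_2^2 + \|F(u,y)\|_2^2 + \langle \xi,(u,y)\rangle.$$
Its critical points are the common zeros of its derivatives along a basis of left-invariant vector fields. These derivatives are $\dim G$ polynomials in $(w,u,y)$ of degree at most $2e$. Together they define a submersion in the variable $\xi$. By parametric transversality we may fix $\xi$ so that they vanish transversally on $\Mat_N^g \times G$, and so that $|\langle \xi,\cdot\rangle| \leq 1$ on $G$.

Let $\Sigma$ be their zero set, a manifold of dimension $n_0$. Embed it in $\bR^{n_1}$, where $n_1 = 2(2g+l+r)N^2$, using the coordinates
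$$q := \epsilon^{-1}(u-w), \qquad u, \qquad y, \qquad t := F(u,y),$$
and give it the induced metric. It is cut out transversally by $n_1-n_0$ polynomials of degree at most $2e$, which express unitarity, criticality and the equation $t=F$. Let $\Sigma_0$ be the compact subset where $\|q\|_2^2 + \|t\|_2^2 \leq 4$.

We first bound the volume of $\Sigma_0$. Choose orthonormal coordinates on $\bR^{n_1}$ and consider the projections of $\Sigma$ onto $n_0$ of them. There are at most $2^{n_1}$ such projections. At each point the squares of their Jacobians sum to $1$, so the absolute values sum to at least $1$. A regular point in a fibre of one of them is a non-degenerate solution of a square polynomial system, so by B\'ezout's theorem each fibre has at most $(2e)^{n_1}$ regular points. As $\Sigma_0$ lies in the ball of radius $(4+g+l)^{1/2}$, the area formula gives
\begin{equation}\label{eq:Upper}
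\vol(\Sigma_0) \leq (4e)^{n_1}(4+g+l)^{n_0/2}\,V_0 \leq C_1^{N^2}V_0.
\end{equation}

Next, let $w$ be within $\epsilon$ of $S$. Then $h_{w,\xi}$ takes a value at most $3$, so its minimum is attained at a point of $\Sigma_0$. The image of $w : \Sigma_0 \to \Mat_N^g$ therefore contains $P_\epsilon(S)$ disjoint open balls of radius $\epsilon/2$. By (\ref{eq:Upper}) there is a point of $\Sigma_0$ at which
\begin{equation}\label{eq:Lower}
|\det dw| \geq C_2^{-N^2}\,\epsilon^{\,n_0-(m+1)N^2}.
\end{equation}

On the tangent space to $\Sigma$ at this point, $dw = du - \epsilon\,dq$, and both $du$ and $dq$ are contractions. Let $j$ be the number of singular values of $du$ which are at least $\epsilon$. All singular values of $dw$ are at most $2$, and at least $n_0-j$ of them are at most $2\epsilon$. So $|\det dw| \leq 2^{n_0}\epsilon^{n_0-j}$, and (\ref{eq:Lower}) gives
$$\epsilon^{(m+1)N^2-j} \geq C_3^{-N^2}.$$
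If $\epsilon_0 < C_3^{-1}$ this forces $j \geq mN^2$. On the span of the corresponding $j$ singular vectors, the length of a vector is at most $\epsilon^{-1}$ times that of its $u$-component. Take $T$ to be the image of this span in the tangent space of $G$.
\end{proof}

\section{Random matchings}\label{sec:Matchings}

A subspace containing a small fraction of the dimensions can be isotropic for any one of the forms $\omega_B$. We show that when $g$ is large it is far from being isotropic for all of them.

Let $H$ be a Euclidean space of dimension $h$, let $T \subset H^g$ be a subspace, and let $X_i : T \to H$ be the coordinate projections. The restriction of $\omega_B$ to $T$ is represented by the operator
$$\Omega_B := \sum_{(i,j) \in B}\Omega_{ij}, \qquad \Omega_{ij} := X_i^*X_j - X_j^*X_i.$$
This is a contraction, being the compression of an orthogonal transformation of $H^g$. We write $\|\cdot\|_{\HS}$ for the Hilbert--Schmidt norm, formed with the unnormalised trace $\Tr$.

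\begin{lem}\label{lem:Matchings}
Let $0<\theta \leq 1$ and $k \geq 1$, and put $\lambda := (\theta^2/2k)^k$. Suppose that $g \geq \max(4,2k/\theta^2)$ is even and that $\dim T \geq \theta gh$. Then there are matchings $B_1,\ldots,B_k$ such that
$$\Big\|\sum_{\nu=1}^k s_\nu\Omega_{B_\nu}\Big\|_{\HS}^2 \geq \lambda gh \qquad \text{for all unit vectors } s \in \bR^k.$$
\end{lem}
\begin{proof}
Choose $B$ uniformly at random. Then $\Omega_B = \sum_{i<j}\sigma_{ij}\Omega_{ij}$, where the random variables $\sigma_{ij} \in \{0,\pm1\}$ are pairwise orthogonal and have mean square $1/(g-1)$. Expanding gives
$$\sum_{i<j}\|\Omega_{ij}\|_{\HS}^2 = \Big\|\sum_i X_iX_i^*\Big\|_{\HS}^2 - \sum_{i,j}\Tr\big((X_iX_j^*)^2\big).$$
The operator $\sum_i X_iX_i^*$ on $H$ has trace $\dim T$, so the first term is at least $(\dim T)^2/h$. The $X_iX_j^*$ are the blocks of the orthogonal projection onto $T$, so the second sum is at most $\sum_{i,j}\|X_iX_j^*\|_{\HS}^2 = \dim T \leq gh$. Thus
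\begin{equation}\label{eq:Mean}
\mathbb{E}\,\|\Omega_B\|_{\HS}^2 \geq (\theta^2g-1)h.
\end{equation}

Let $W$ be an operator on $T$ with $\|W\|_{\HS}=1$. Then
$$\sum_{i,j}\langle X_i^*X_j,W\rangle_{\HS}^2 = \sum_{i,j}\big(\Tr X_iWX_j^*\big)^2 \leq h\sum_{i,j}\|X_iWX_j^*\|_{\HS}^2 = h,$$
so $\mathbb{E}\,\langle\Omega_B,W\rangle_{\HS}^2 \leq 2h/(g-1) \leq h$. With (\ref{eq:Mean}), this shows that the mean square distance from $\Omega_B$ to any space of operators of dimension less than $k$ is at least $(\theta^2g-k)h \geq \theta^2gh/2$.

We may therefore choose the $B_\nu$ in turn so that $\Omega_{B_\nu}$ has squared distance at least $\theta^2gh/2$ from the span of its predecessors. The Gram matrix of the $\Omega_{B_\nu}$, divided by $gh$, then has determinant at least $(\theta^2/2)^k$ and trace at most $k$. Its least eigenvalue is thus at least $\lambda$.
\end{proof}

\section{Proof of the main theorem}\label{sec:Proof}

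Fix an integer $k \geq 1$ and an even $g$. A linear relation between Hochschild homology classes is a consequence of finitely many equations in the algebra. The following definition records these equations in a form which does not mention the algebra.

\begin{defn}\label{defn:Certificate}
A \emph{certificate} is a finite set $\cF \subset \Lambda_l$, for some $l$, with the following property. For each $k$-tuple of matchings $(B_1,\ldots,B_k)$ there is an identity in $\Lambda_l^{\otimes 3}$
\begin{equation}\label{eq:Certificate}
\sum_{\nu=1}^k n_\nu\,\Delta c_{B_\nu} = c' + b(c'') + \sum_{\mu} f_{0\mu} \otimes f_{1\mu} \otimes f_{2\mu},
\end{equation}
in which
\begin{enumerate}[(a)]
\item the $n_\nu$ are integers, not all zero;
\item $c'$ involves at most $512k$ of the letters $y_i$, and no other letters;
\item the last sum is finite, and for each $\mu$ one of $f_{0\mu},f_{1\mu},f_{2\mu}$ lies in $\cF$.
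\end{enumerate}
A tuple $u \in U(P)^g$ \emph{solves} $\cF$ if there is a $y \in U(P)^l$ with $f(u,y)=0$ for all $f \in \cF$.
\end{defn}

There are only countably many certificates.

\begin{lem}\label{lem:Certificate}
Let $P$ be a II$_1$ factor such that the image of $H_2(U(\Mat_2(P));\bZ)$ in $K_2(\Mat_2(P))$ has rank less than $k$. Then every $u \in U(P)^g$ solves some certificate.
\end{lem}
\begin{proof}
For each $k$-tuple of matchings the classes $\Delta_*\kappa_{B_\nu}(u)$ are linearly dependent over $\bQ$. So there are integers $n_\nu$, not all zero, and a Hochschild 3-chain $\bar c''$ of $\Mat_2(P)$, with
$$\sum_\nu n_\nu\,\Delta c_{B_\nu}(u) = \sum_\nu n_\nu\,\Delta c'_{B_\nu} + b(\bar c'').$$
By polar decomposition, every contraction in $P$ is the average of two unitaries. There are finitely many tuples of matchings, so there is a finite tuple of unitaries $y$ such that all these chains lift along the evaluation map $\pi : \Lambda_l \to \Mat_2(P)$ at $(u,y)$.

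Each $c'_B$ lies in a group generated by 64 unitary $2 \times 2$ matrices, whose entries require $64 \cdot 4 \cdot 2 = 512$ letters. So the first sum on the right has a lift $c'$ satisfying (b). Let $c''$ be a lift of $\bar c''$. Then $\sum_\nu n_\nu\Delta c_{B_\nu} - c' - b(c'')$ lies in the kernel of $\pi^{\otimes 3}$. As we work over a field, it is a finite sum of elementary tensors each having an entry in $\ker\pi$. Let $\cF$ consist of these entries, for all tuples of matchings.
\end{proof}

\begin{prop}\label{prop:Bound}
Let $0<\theta \leq 1$ and $\lambda = (\theta^2/2k)^k$, and suppose that $g > 520k^2/\lambda$. If $P$ is a tracial von Neumann algebra and $u \in U(P)^g$ solves a certificate, then
$$\delta_0(u:P) \leq 2\theta g+1.$$
\end{prop}
\begin{proof}
Let the certificate $\cF$ vanish at $(u,y)$, and fix its identities (\ref{eq:Certificate}). Put $m = 2\theta g$, and suppose that $\delta_0(u:y) > m+1$. Regard $\cF$ as a polynomial map $U(N)^{g+l} \to \Mat_N^r$ with $r = 4|\cF|$. Its degree is bounded independently of $N$, so Proposition \ref{prop:Sard} provides an $\epsilon_0$. Fix $\epsilon \leq \epsilon_0$ with
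$$p_{2\epsilon}(u:y) > (m+1)|\log\epsilon|.$$
From now on $C$ denotes constants which may depend on everything fixed so far, but not on $N$ or on the small number $\gamma \in (0,1)$ that we now introduce.

Contractions whose law is close to that of $(u,y)$ are close in $\|\cdot\|_2$ to unitaries at which $\cF$ is small. So for every $\gamma$ there is an $N$ for which the hypothesis of Proposition \ref{prop:Sard} holds with $F = \gamma^{-1}\cF$. We obtain a point of $U(N)^{g+l}$ and a space $T$ of tangent vectors such that
\begin{equation}\label{eq:Small}
\|f\|_2 \leq 2\gamma, \qquad \|D_vf\|_2 \leq C\gamma|v|, \qquad \|v\|_2 \leq C|v|
\end{equation}
for all $f \in \cF$ and $v \in T$.

Identify $T$ with its image in $H^g$, where $H = \Mat_N$ has dimension $h = 2N^2$, so that its norm is $|v|$. Then $\dim T \geq \theta gh$, and $g$ is large enough for Lemma \ref{lem:Matchings}. Let $B_1,\ldots,B_k$ be the matchings it gives. Take the identity (\ref{eq:Certificate}) for these, let $s \in \bR^k$ be the unit vector in the direction of $(n_\nu)$, and put $\Omega := \sum_\nu s_\nu\Omega_{B_\nu}$. Then
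\begin{equation}\label{eq:Large}
\|\Omega\| \leq \sqrt{k} \qquad\text{and}\qquad \|\Omega\|_{\HS}^2 \geq \lambda gh.
\end{equation}

We shall find a subspace of small codimension on which $\Omega$ is small. For each $\mu$ with $f_{0\mu} \in \cF$, let $e_\mu \in \Mat_{2N}$ be the spectral projection of $(f_{0\mu}^*f_{0\mu})^{1/2}$ for the interval $(\sqrt\gamma,\infty)$. By (\ref{eq:Small}) it has rank at most $8\gamma N$, and $f_{0\mu}(1-e_\mu)$ has operator norm at most $\sqrt\gamma$. Let $T_0 \subset T$ consist of those $v$ such that
\begin{itemize}
\item each letter occurring in $c'$ has zero derivative along $v$, and
\item $e_\mu D_vf_{1\mu} = 0$ for each such $\mu$.
\end{itemize}
The first condition has codimension at most $512kN^2$, and the second at most $32\gamma N^2$ for each $\mu$. For small $\gamma$ the codimension of $T_0$ is therefore at most $513kN^2$.

Apply $\phi_{v,v'}$ to (\ref{eq:Certificate}), with $v,v' \in T_0$. It vanishes on $c'$ by the first condition, and on $b(c'')$ by (\ref{eq:Cocycle}). A term with $f_{1\mu}$ or $f_{2\mu}$ in $\cF$ contributes at most $C\gamma|v||v'|$, by (\ref{eq:Small}). In a term with $f_{0\mu} \in \cF$ the second condition lets us replace $f_{0\mu}$ by $f_{0\mu}(1-e_\mu)$, so it contributes at most $C\sqrt\gamma\,|v||v'|$. Lemma \ref{lem:Form} now gives
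$$|\langle v,\Omega v'\rangle| \leq \Big(\frac{\sqrt k}{g} + C\sqrt\gamma\Big)|v||v'| \leq \frac{2\sqrt k}{g}\,|v||v'|$$
on $T_0$, provided $\gamma$ was taken small enough. Writing $\Omega$ in blocks with respect to $T_0$ and its orthogonal complement, we find
$$\|\Omega\|_{\HS}^2 \leq \frac{4k}{g^2}\cdot gh + 2k\cdot 513kN^2 \leq 520k^2h.$$
This contradicts (\ref{eq:Large}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Let $\widetilde M$ be $M$ in case (i) and $M^\omega$ in case (ii). Let $x$ be an $n$-tuple of contractions with $\delta_0(x:\widetilde M) \geq 1+c$, where $0<c \leq 1$. Suppose that the image of $H_2(U(pMp);\bZ)$ in $K_2(M)$ has rank less than $k$. Put $\theta = c/16n$, and choose $d$ so large that $2/d$ is at most the trace of $p$, that $cd^2>4$, and that $g = 2nd^2$ satisfies the hypothesis of Proposition \ref{prop:Bound}.

Write $M = \Mat_d(P)$. Then $\widetilde M = \Mat_d(\widetilde P)$, where $\widetilde P$ is $P$ or $P^\omega$. The corner $\Mat_2(P)$ of $M$ is unitarily conjugate to a corner of $pMp$, and its inclusion in $M$ is an isomorphism on $K_2$ by Morita invariance. So by Lemma \ref{lem:Certificate} every tuple in $U(P)^g$ solves a certificate.

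We claim that there is an open ball in $U(\widetilde P)^g$, for the metric $\|\cdot\|_2$, all of whose points solve certificates. In case (i) there is nothing to prove. In case (ii), the space $U(P)^g$ is complete and there are countably many certificates. By Baire's theorem the solutions of a single certificate $\cF$ are dense in some open ball of $U(P)^g$. Each point of the ball in $U(P^\omega)^g$ with the same centre and radius is then represented by a sequence of solutions of $\cF$, and so solves $\cF$.

Let $u$ be the centre of the ball. Lemma \ref{lem:Corner} gives a $g$-tuple $z$ of self-adjoint contractions in $\widetilde P$ with $\delta_0(z:\widetilde P) \geq cd^2$. For small $t>0$ the tuple of unitaries
$$u'_j := u_j\big((1-t^2z_j^2)^{1/2} + itz_j\big)$$
also lies in the ball. As $z_j = t^{-1}\mathrm{Im}(u_j^*u'_j)$, Lemma \ref{lem:Subadditive} and Proposition \ref{prop:Bound} give
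$$cd^2 \leq \delta_0(u:\widetilde P) + \delta_0(u':\widetilde P) \leq 4\theta g+2 = \tfrac12cd^2+2.$$
This contradicts the choice of $d$.
\end{proof}

\section{Elementary equivalence}\label{sec:Elementary}

We use the model theory of tracial von Neumann algebras of Farah, Hart and Sherman \cite{FHS}, through the fact that ultraproducts along $\omega$ are countably saturated. The following lemma is in the spirit of Jekel's study of the entropy of types \cite{Jekel}.

\begin{lem}\label{lem:Matrix}
The factor $\mathcal{Q} = \prod_\omega \Mat_{N_i}$, where $N_i \to \infty$, contains a pair $x$ with $\delta_0(x:\mathcal{Q}) \geq 2$.
\end{lem}
\begin{proof}
Let $\mu_N$ be normalised Lebesgue measure on the pairs of self-adjoint contractions in $\Mat_N$. A uniformly random point of the $\|\cdot\|_2$-unit ball of self-adjoint matrices has operator norm at most $3$ with probability tending to one. Hence there is a constant $C$ such that, for large $N$, every $\epsilon$-ball has $\mu_N$-measure at most $(C\epsilon)^{2N^2}$.

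Enumerate as $\varphi_1,\varphi_2,\ldots$ the functions $\max_w|\tr w(X,Y)-a_w|$, where $Y$ is a tuple of any finite length, $w$ runs over a finite set of $*$-monomials, and $a_w \in \bQ[\sqrt{-1}]$. Let $\psi_j(X)$ be the infimum of $\varphi_j(X,Y)$ over contractions $Y$. The map $\Psi = (\psi_j)$ takes values in a compact metrisable product of intervals. Choose a point $t$ in the support of $\lim_\omega\Psi_*\mu_{N_i}$, and pairs $X_i$ with $\lim_\omega\Psi(X_i) = t$. Let $x$ be the pair in $\mathcal{Q}$ which they represent.

Let $y$ be a tuple of contractions in $\mathcal{Q}$ and $\cO$ a neighbourhood of the law of $(x,y)$. Choose $j$ and $\eta$ so that $\varphi_j(x,y)<\eta$ and $\cO$ contains all laws with $\varphi_j<\eta$. Then $t_j<\eta$, so $\lim_\omega\mu_{N_i}\{\psi_j<\eta\}>0$. As $\{\psi_j<\eta\} \subset \Gamma_{N_i}(\cO)$, it follows that $p_\epsilon(x:y) \geq -2\log(C\epsilon)$.
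\end{proof}

\begin{cor}\label{cor:Elementary}
The conclusion of Theorem \ref{Main} holds for every II$_1$ factor $M$ which is elementarily equivalent either to a factor generated by a finite tuple $x$ with $\delta_0(x)>1$, or to a matrix ultraproduct $\prod_\omega \Mat_{N_i}$.
\end{cor}
\begin{proof}
By Lemma \ref{lem:Generate} or Lemma \ref{lem:Matrix}, $M$ is elementarily equivalent to an ultraproduct $\mathcal{Q}$ containing a tuple $x$ with $\delta_0(x:\mathcal{Q})>1$. By saturation of $M^\omega$, it contains a tuple $x'$ of the same type as $x$. By saturation of $\mathcal{Q}$, for each $y'$ in $M^\omega$ there is a $y$ in $\mathcal{Q}$ such that $(x,y)$ and $(x',y')$ have the same law. Thus $\delta_0(x':M^\omega) \geq \delta_0(x:\mathcal{Q})>1$, which is hypothesis (ii).
\end{proof}

\section{Homology of the unitary group}\label{sec:Homology}

As $U(M)$ is perfect it has a universal central extension, and under the hypotheses of Theorem \ref{Main} the kernel has infinite rank. Because the classes exist in arbitrarily small corners, they can also be multiplied.

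\begin{cor}
Let $M$ be as in Theorem \ref{Main} or Corollary \ref{cor:Elementary}. Then $H_{2j}(U(M);\bQ)$ is infinite-dimensional for every $j \geq 1$.
\end{cor}
\begin{proof}
Choose non-zero projections $p_1,\ldots,p_j$ with sum $1$. The homomorphism
$$U(p_1Mp_1) \times \cdots \times U(p_jMp_j) \longrightarrow U(M) \longrightarrow GL(M)$$
is conjugate to the block sum of the maps $u \mapsto u+1-p_i$. So it sends cross products of homology classes to Pontryagin products. By the Milnor--Moore theorem applied to $BGL(M)^+$, the ring $H_*(GL(M);\bQ)$ is the free graded-commutative algebra on $K_{>0}(M) \otimes \bQ$. In particular, multiplication by a non-zero element of $K_2(M) \otimes \bQ$ is injective.

For each $i \geq 2$ fix a class in $H_2(U(p_iMp_i);\bQ)$ with non-zero image in $K_2(M) \otimes \bQ$. As the class in the first corner varies, Theorem \ref{Main} shows that the products span an infinite-dimensional space.
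\end{proof}

\begin{rem}
We do not prove a converse to Theorem \ref{Main}, and the method gives no information about $K_2(M)$ when both hypotheses fail. Nor does it produce classes in $K_n(M)$ for $n \geq 3$, since the higher homology classes above are all decomposable. It would be interesting to know whether a II$_1$ factor with property (T) can have non-zero $K_2$.
\end{rem}

\begin{thebibliography}{HKSY26}

\bibitem[BDJ08]{BDJ} N.~P. Brown, K.~J. Dykema and K.~Jung, \emph{Free entropy dimension in amalgamated free products}, Proc. London Math. Soc. \textbf{97} (2008).

\bibitem[Bro67]{Broise} M.~Broise, \emph{Commutateurs dans le groupe unitaire d'un facteur}, J. Math. Pures Appl. \textbf{46} (1967).

\bibitem[DT19]{DT} P.~A. Dowerk and A.~Thom, \emph{Bounded normal generation and invariant automatic continuity}, Adv. Math. \textbf{346} (2019); arXiv:1506.08549.

\bibitem[FH80]{FH} T.~Fack and P.~de la Harpe, \emph{Sommes de commutateurs dans les alg\`ebres de von Neumann finies continues}, Ann. Inst. Fourier \textbf{30} (1980), no.~3, 49--73.

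\bibitem[FHS14]{FHS} I.~Farah, B.~Hart and D.~Sherman, \emph{Model theory of operator algebras II: model theory}, Israel J. Math. \textbf{201} (2014).

\bibitem[Gol84]{Goldman} W.~M. Goldman, \emph{The symplectic nature of fundamental groups of surfaces}, Adv. Math. \textbf{54} (1984).

\bibitem[HM83]{HM} P.~de la Harpe and D.~McDuff, \emph{Acyclic groups of automorphisms}, Comment. Math. Helv. \textbf{58} (1983).

\bibitem[HJK21]{HJK} B.~Hayes, D.~Jekel and S.~Kunnawalkam Elayavalli, \emph{Vanishing first cohomology and strong 1-boundedness for von Neumann algebras}, arXiv:2110.12324.

\bibitem[HKSY26]{HKSY} J.~Huang, K.~Kudaybergenov, F.~Sukochev and B.~Yan, \emph{Derivations and the first $L^2$-cohomology of free group factors}, arXiv:2611.32121.

\bibitem[Jek23]{Jekel} D.~Jekel, \emph{Covering entropy for types in tracial $W^*$-algebras}, J. Log. Anal. \textbf{15} (2023).

\bibitem[Jun03]{JungLemma} K.~Jung, \emph{A free entropy dimension lemma}, Pacific J. Math. \textbf{211} (2003).

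\bibitem[Jun16]{JungRank} K.~Jung, \emph{The rank theorem and $L^2$-invariants in free entropy: global upper bounds}, preprint, 2016.

\bibitem[Kar92]{Karshon} Y.~Karshon, \emph{An algebraic proof for the symplectic structure of moduli space}, Proc. Amer. Math. Soc. \textbf{116} (1992).

\bibitem[Lod98]{Loday} J.-L. Loday, \emph{Cyclic homology}, second ed., Springer, 1998.

\bibitem[LR93]{LR} W.~L\"uck and M.~R{\o}rdam, \emph{Algebraic $K$-theory of von Neumann algebras}, $K$-Theory \textbf{7} (1993).

\bibitem[Sar24]{Sarkowicz} P.~Sarkowicz, \emph{Universal covering groups of unitary groups of von Neumann algebras}, arXiv:2408.13710.

\bibitem[Shl21]{Shlyakhtenko} D.~Shlyakhtenko, \emph{Von Neumann algebras of sofic groups with $\beta_1^{(2)}=0$ are strongly 1-bounded}, J. Operator Theory \textbf{85} (2021).

\bibitem[Voi96]{Voiculescu} D.~Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory III: the absence of Cartan subalgebras}, Geom. Funct. Anal. \textbf{6} (1996).

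\bibitem[YC04]{YC} Y.~Yomdin and G.~Comte, \emph{Tame geometry with application in smooth analysis}, Lecture Notes in Math. 1834, Springer, 2004.

\end{thebibliography}

\end{document}
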